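\documentclass[reqno]{amsart}
\usepackage{enumerate,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\levi}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}

\title{An algebraic manifold with vanishing Hodge cohomology is not necessarily Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32E10, 32L05, 32C35, 14F17}
\begin{document}

\begin{abstract}
We settle the algebraic form of a question of Serre in every dimension. A smooth complex algebraic variety with $H^q(Y,\Omega^p)=0$ for all $p\geq0$, $q>0$ is Stein if its dimension is at most two, and need not be Stein in any higher dimension. The counterexample is the universal vector extension of the Legendre family of elliptic curves. Its analytic Dolbeault cohomology is not Hausdorff, and it is also an algebraic counterexample to Serre's problem on bundles with Stein base and Stein fibre. The proof rests on a necessary and sufficient condition for a flat $(\cx^*)^d$-bundle over an arbitrary open Riemann surface to be Stein.
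\end{abstract}

\maketitle

\section{Introduction}

By Cartan's Theorem B, the groups $H^q(X,\Omega^p)$, $q>0$, of a Stein manifold $X$ are zero. Serre \cite{serre} asked in 1953 whether the converse holds. The relation between Steinness and cohomology depends on the class of forms used: Chakrabarti and Shaw \cite{cs} found a smoothly bounded Stein domain whose $L^2$-cohomology is not even Hausdorff. This paper is about the converse implication, for algebraic forms.

Call a smooth connected complex algebraic variety $Y$ {\em Hodge-acyclic} if
\[ H^q(Y,\Omega^p_Y)=0\qquad\text{for all } p\geq0,\ q>0,\]
where the sheaves are algebraic and the topology is the Zariski topology. Affine varieties are Hodge-acyclic. So is {\em Serre's surface}, the nontrivial affine line bundle over an elliptic curve with trivial linear part. It has no nonconstant regular function, but it is biholomorphic to $(\cx^*)^2$ and hence Stein. The algebraic form of Serre's question asks whether every Hodge-acyclic variety is Stein; see \cite{peternell,kumar,zh1,zh3}. The answer depends on the dimension.

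\begin{theorem}\label{thm-main}
\begin{enumerate}[(a)]
\item Every Hodge-acyclic variety of dimension at most two is Stein.
\item For each $n\geq3$ there is a quasi-projective Hodge-acyclic variety of dimension $n$ which is not Stein. For $n=3$ there is such a variety $Y$ with a morphism to $\cx\setminus\{0,1\}$ which is a holomorphic fibre bundle with fibre $(\cx^*)^2$. Every holomorphic function on $Y$ is constant on the fibres. For $0\leq p\leq3$, the analytic Dolbeault group $H^{p,1}(Y)$ is nonzero and its natural topology is indiscrete.
\end{enumerate}
\end{theorem}

The threefold $Y$ is obtained by forming Serre's surface over each curve of the family $y^2=x(x-1)(x-t)$. It also bears on a second problem of \cite{serre}: whether a holomorphic bundle with Stein base and Stein fibre is Stein. For $Y$ the total space, the base and the projection are all algebraic.

Our main tool is a complete solution of this second problem for flat torus bundles over Riemann surfaces. Let $\rho:\pi_1(S)\to GL_d(\zz)$ be a representation, and let $E\to S$ be the flat bundle with fibre $(\cx^*)^d$ on which $\pi_1(S)$ acts by the corresponding monomial maps. If $S$ is an open Riemann surface, exhaust it by relatively compact domains $D_j$ as in Section~\ref{sec-def}. Write $D_j=\Delta/\Gamma_j$, where $\Delta$ is the unit disc and $\Gamma_j\subset\pi_1(S)$.

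\begin{theorem}\label{thm-criterion}
Over an open Riemann surface, $E$ is Stein if and only if
\[ \sum_{\gamma\in\Gamma_j}\norm{\rho(\gamma)}\,\abs{\gamma'(0)}<\infty\qquad\text{for every } j.\]
\end{theorem}

Over an algebraic base the criterion becomes a condition on the group alone.

\begin{theorem}\label{thm-algebraic}
Let $S$ be a smooth connected affine variety, or a parabolic open Riemann surface. Then $E$ is Stein if and only if a subgroup of finite index in $\rho(\pi_1(S))$ is unipotent.
\end{theorem}

In both settings we also determine all holomorphic functions on $E$.

Hodge-acyclic surfaces were classified by Mohan Kumar \cite{kumar}. Besides affine surfaces and Serre's surfaces, his list contains two families of rational surfaces, whose Steinness is recorded as open in \cite{zh1,zh3}. These are the spaces of initial conditions of two Painlev\'e equations, so the Riemann--Hilbert correspondence (see \cite{ps}) predicts part (a). Our proof is independent of that theory and uses the ideas of Ueda \cite{ueda}. In dimension three, Zhang \cite{zh2} constructed a nonaffine, nonproduct Hodge-acyclic variety from a family of such surfaces, and asked in \cite{zh3} whether it is Stein. Corollary~\ref{cor-abelian} below decides Steinness for the universal vector extension of every abelian scheme over a smooth affine base.

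Non-Stein bundles with Stein base and fibre were first found by Skoda \cite{skoda}. Demailly \cite{demailly} gave further examples and observed non-Hausdorff cohomology on them. Monomial monodromy, and its analysis through Laurent coefficients, go back to C\oe ur\'e and Loeb \cite{cl}. The closest predecessor of Theorem~\ref{thm-criterion} is the theorem of Zaffran \cite{zaffran}, which finds the exact threshold when $S$ is an annulus. Annuli do not detect our example: the pullback of $Y$ to any covering of the base with cyclic fundamental group is Stein.

\section{Definitions and notation}\label{sec-def}

Let $S$ be a connected complex manifold with universal cover $\widetilde S$, and let $\Gamma=\pi_1(S)$ act on a lattice $M\cong\zz^d$. Put $T=\operatorname{Hom}(M,\cx^*)$ and $\chi_m(\tau)=\tau(m)$. The group $\Gamma$ acts on $T$ so that $\chi_{\gamma m}(\gamma\tau)=\chi_m(\tau)$, and the {\em flat torus bundle} of $M$ is
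\[ E(M)=(\widetilde S\times T)/\Gamma.\]
An invariant sublattice $M'$ with $M/M'$ torsion free gives a surjection $E(M)\to E(M')$, whose fibres are tori of dimension $\operatorname{rank}(M/M')$. We write $M_u$ for the largest invariant sublattice on which some subgroup of finite index acts unipotently.

Choose a Riemannian metric on the flat vector bundle with fibre $M\otimes\rl$. It gives norms $\norm{\cdot}_x$, $x\in\widetilde S$, with $\norm{\gamma m}_{\gamma x}=\norm{m}_x$. We fix a base point $o\in\widetilde S$ and write $\norm{\cdot}=\norm{\cdot}_o$.

A holomorphic function $f$ on $E(M)$ has a Laurent expansion $f=\sum_m f_m(x)\chi_m(\tau)$ with $f_m\in\oo(\widetilde S)$. For each compact $K\subset S$ there is a constant $C$ with
\begin{equation}\label{eq-cauchy}
\abs{f_m(x)}\leq Ce^{-\norm{m}_x}\qquad\text{for all $m$ and all $x$ lying over $K$.}
\end{equation}
Indeed, consider the points $(x,\tau)$ with $x$ over $K$ for which the linear form $\log\abs{\tau}$ has norm at most $1$, in the norm dual to $\norm{\cdot}_x$. They have compact image in $E(M)$. Apply Cauchy's inequality on the real torus among them where $\abs{\chi_m}=e^{\norm{m}_x}$.

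Now let $S$ be an open Riemann surface. Choose a real-analytic strictly subharmonic exhaustion $\varphi$ and regular values $c_j\nearrow\infty$. Let $D_j$ be the component of $\{\varphi<c_j\}$ containing the image of $o$. By the maximum principle $S\setminus D_j$ has no compact component, so $\Gamma_j=\pi_1(D_j)$ injects into $\Gamma$. The component $\widetilde D_j\ni o$ of the preimage of $D_j$ is therefore simply connected. We identify it with $\Delta$, sending $o$ to $0$. Then $\Gamma_j$ is a Fuchsian group, and the boundary of $\widetilde D_j$ in $\widetilde S$ is identified with the ordinary set $O_j\subset b\Delta$ of $\Gamma_j$. For $m\in M$ put
\[ B_j(m)=\sum_{\gamma\in\Gamma_j}\norm{\gamma m}\,\abs{\gamma'(0)}.\]

\begin{lemma}\label{lem-series}
The set $O_j$ has full measure in $b\Delta$. The series $B_j(m)$ converges if and only if $\int_{O_j}\norm{m}_\zeta\abs{d\zeta}<\infty$.
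\end{lemma}
\begin{proof}
The Poisson integral of the characteristic function of $b\Delta\setminus O_j$ descends to a harmonic function on $D_j$ with boundary values zero. Hence it vanishes.

Let $F\Subset O_j$ be a Borel fundamental set for $\Gamma_j$. The integral equals
\[ \sum_{\gamma\in\Gamma_j}\int_F\norm{\gamma^{-1}m}_\zeta\abs{\gamma'(\zeta)}\abs{d\zeta}.\]
The norms $\norm{\cdot}_\zeta$, $\zeta\in F$, are uniformly equivalent to $\norm{\cdot}$. Also $\abs{\gamma'(\zeta)}=\abs{\gamma'(0)}\abs{\zeta-\gamma^{-1}(0)}^{-2}$, and the orbit of $0$ stays at a positive distance from $F$. Since $\gamma$ and $\gamma^{-1}$ have derivatives of the same modulus at $0$, the sum is comparable to $B_j(m)$.
\end{proof}

Define
\[ M_0=\{m\in M\colon B_j(m)<\infty\text{ for all } j\}.\]
This is a sublattice, and $M/M_0$ is torsion free. By the Schwarz lemma $B_j\leq B_{j+1}$, and convergence of $B_j(m)$ is preserved when $m$ is moved by $\Gamma_j$. Therefore $M_0$ is $\Gamma$-invariant.

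The surface $S$ is {\em parabolic} if each compact set admits compactly supported smooth functions $\psi$, equal to $1$ on that set, with arbitrarily small Dirichlet integral. Logarithmic cutoffs at the punctures show that smooth affine curves are parabolic.

\section{Holomorphic functions on flat torus bundles}\label{sec-tool}

\begin{proposition}\label{prop-tool}
Let $S$ be an open Riemann surface. Then $E(M_0)$ is Stein, and every holomorphic function on $E(M)$ is pulled back from $E(M_0)$.
\end{proposition}
\begin{proof}
Let $f\in\oo(E(M))$ and suppose that $f_m\not\equiv0$. By \eqref{eq-cauchy}, $f_m$ is a bounded holomorphic function on $\widetilde D_j=\Delta$, and $\log\abs{f_m(\zeta)}\leq\log C-\norm{m}_\zeta$ on $O_j$. The logarithm of the boundary modulus of a nonzero bounded holomorphic function is integrable. So Lemma~\ref{lem-series} gives $m\in M_0$. This proves the second assertion.

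For the first we may assume $M=M_0$. Fix $j$. The function
\[ g(\zeta)=\max\{\norm{v}_\zeta\colon v\in M\otimes\rl,\ \norm{v}=1\}\]
is integrable on $O_j$. Choose $t_k>0$ with $t_{k+1}\geq2t_k$ and $\int_{\{g\geq t_k\}}g\leq2^{-k}$, and put
\[ \phi(t)=t\,\bigl(1+\#\{k\colon t_k\leq t\}\bigr).\]
Then $\phi$ is increasing, $\phi(t)/t\to\infty$, $\phi(2t)\leq4\phi(t)$, and $\phi(g)$ is integrable. It follows that $\zeta\mapsto\phi(\norm{m}_\zeta)$ is integrable for each $m\in M$. Let $h_m$ be its Poisson integral.

By conformal invariance, $h_{\gamma m}\circ\gamma=h_m$ for $\gamma\in\Gamma_j$. Integrating over one closed arc of $O_j$ gives, on each compact subset of $\Delta$, a bound $h_m\geq c\,\phi(c\norm{m})$ with $c>0$ independent of $m$. Since $\phi$ is superlinear, the series
\[ \Psi(x,\tau)=\sum_{m\in M}e^{-h_m(x)}\abs{\chi_m(\tau)}^2\]
converges locally uniformly on $\Delta\times T$. Each term is the squared modulus of a holomorphic function. So $\Psi$ is smooth and plurisubharmonic, and it descends to $E(M)|_{D_j}$.

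The terms indexed by a basis of $M$ and by its negative show two things: $\Psi$ is strictly plurisubharmonic on each fibre, and it is proper over each compact subset of $D_j$. Hence $\Psi+(c_j-\varphi)^{-1}$ is a strictly plurisubharmonic exhaustion, and $E(M)|_{D_j}$ is Stein by Grauert's theorem \cite{grauert}.

Finally, $E(M)|_{D_j}$ is a component of a sublevel set of the plurisubharmonic function $\varphi$ on the Stein manifold $E(M)|_{D_{j+1}}$. It is therefore Runge there. An increasing union of Stein manifolds, each Runge in the next, is Stein.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
The series all converge exactly when $M_0=M$, and then $E(M)$ is Stein. If $M_0\neq M$, holomorphic functions are constant on the positive-dimensional fibres of $E(M)\to E(M_0)$.
\end{proof}

\begin{lemma}\label{lem-unip}
If $S$ is a Stein manifold, then $E(M_u)$ is Stein.
\end{lemma}
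\begin{proof}
Steinness passes up and down finite unramified coverings, so we may assume that $\Gamma$ acts unipotently on $M_u$. By Kolchin's theorem, $M_u$ then has an invariant flag with successive quotients $\zz$, on which the action is trivial. Thus $E(M_u)\to S$ is a tower of principal $\cx^*$-bundles. A principal $\cx^*$-bundle over a Stein manifold is Stein \cite{mm}.
\end{proof}

The next result is in the spirit of Furstenberg's theorem on the growth of random matrix products. The argument we give is direct.

\begin{proposition}\label{prop-parabolic}
If $S$ is a parabolic open Riemann surface, then $M_0=M_u$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem-unip} and Proposition~\ref{prop-tool}, applied to $M_u$, give $M_u\subset M_0$. For the converse, let $W$ be an irreducible subquotient of the real representation $M_0\otimes\rl$, and put $k=\dim W$. We claim that $W$ has a $\Gamma$-invariant norm.

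Give $W$ the quotient norms $\norm{\cdot}_x$. By Lemma~\ref{lem-series}, $\zeta\mapsto\norm{w}_\zeta$ is integrable on $O_j$ for each $w\in W$. Let $N_j(x,w)$, $x\in\widetilde D_j$, be its Poisson integral. This function is harmonic in $x$, is a norm in $w$, and satisfies $N_j(\gamma x,\gamma w)=N_j(x,w)$ for $\gamma\in\Gamma_j$. Multiply it by a constant so that $\max_{\norm{w}=1}N_j(o,w)=1$.

By Harnack's inequality, a subsequence converges locally uniformly on $\widetilde S\times W$. The limit $N\not\equiv0$ is harmonic in $x$, is a seminorm in $w$, and is $\Gamma$-invariant. By the minimum principle the null space of $N(x,\cdot)$ does not depend on $x$. It is therefore a proper invariant subspace, and so it is zero.

Let $d\sigma$ be the measure on the unit sphere of $W$, and define
\[ \lambda(x)=-\frac1k\log\int N(x,w)^{-k}\,d\sigma(w).\]
The integral is $k$ times the volume of the unit ball of $N(x,\cdot)$. Hence $\lambda\circ\gamma-\lambda$ is constant for each $\gamma$, and $d\lambda$ descends to $S$.

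In a local coordinate $z$, put $a=\partial_z\log N$. Harmonicity of $N$ gives $\partial_z\partial_{\bar z}\log N=-\abs{a}^2$. Let $\nu_x$ be the probability measure proportional to $N(x,w)^{-k}d\sigma(w)$. Differentiation under the integral gives $\lambda_z=\int a\,d\nu_x$ and
\begin{equation}\label{eq-lambda}
-\lambda_{z\bar z}=\int\abs{a}^2d\nu_x+k\left(\int\abs{a}^2d\nu_x-\abs{\lambda_z}^2\right)\geq\int\abs{a}^2d\nu_x\geq\abs{\lambda_z}^2.
\end{equation}
Fix a conformal metric on $S$ and put $\mu=-\operatorname{div}\nabla\lambda$, so that $\mu\geq\abs{\nabla\lambda}^2$. For a smooth compactly supported $\psi$ on $S$,
\[ \int\psi^2\mu=2\int\psi\,\nabla\psi\cdot\nabla\lambda\leq2\left(\int\abs{\nabla\psi}^2\right)^{1/2}\left(\int\psi^2\mu\right)^{1/2}.\]
Thus $\int\psi^2\mu\leq4\int\abs{\nabla\psi}^2$, and parabolicity forces $\mu=0$. By \eqref{eq-lambda}, $a=0$. So $N$ is independent of $x$, and it is the invariant norm we wanted.

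It follows that every eigenvalue of every $\gamma\in\Gamma$ on $M_0$ has modulus $1$. Suppose that $\gamma$ acts trivially on $M_0/3M_0$, and let $\alpha$ be one of its eigenvalues. Then $(\alpha-1)/3$ is an algebraic integer, all of whose conjugates have modulus at most $2/3$. Hence $\alpha=1$. These elements $\gamma$ form a subgroup of finite index, so $M_0\subset M_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-algebraic}]
We prove the more precise statement that $E(M_u)$ is Stein and that
\begin{equation}\label{eq-reduction}
\oo(E(M))=\oo(E(M_u)).
\end{equation}
The first assertion is Lemma~\ref{lem-unip}. For a parabolic Riemann surface, \eqref{eq-reduction} follows from Propositions~\ref{prop-tool} and \ref{prop-parabolic}.

Let $S\subset\cx^N$ be a smooth affine variety of higher dimension. By Bertini's theorem and the Lefschetz theorem \cite{gm}, a general linear section of dimension one is a smooth connected affine curve $C$ with $\pi_1(C)\to\pi_1(S)$ surjective. In particular $C$ and $S$ define the same lattice $M_u$. If $f\in\oo(E(M))$ and $m\notin M_u$, the one-dimensional case shows that $f_m$ vanishes over $C$. Such curves cover a dense subset of $S$, so $f_m\equiv0$.
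\end{proof}

For surfaces with boundary, Theorem~\ref{thm-criterion} can be stated without an exhaustion.

\begin{corollary}\label{cor-bordered}
Let $S=\Delta/\Gamma$ be the interior of a compact Riemann surface with nonempty boundary. Then $E(M)$ is Stein if and only if
\[ \sum_{\gamma\in\Gamma}\norm{\rho(\gamma)}\abs{\gamma'(0)}^s<\infty\qquad\text{for every } s>1.\]
\end{corollary}
\begin{proof}
For large $j$ we have $\Gamma_j=\Gamma$. Let $d(\gamma)$ and $d_j(\gamma)$ be the hyperbolic distances from $o$ to $\gamma o$ in $\widetilde S$ and in $\widetilde D_j$, with curvature $-1$. In the two uniformizations, $\abs{\gamma'(0)}$ is comparable to $e^{-d(\gamma)}$ and to $e^{-d_j(\gamma)}$ respectively.

Since $D_j\Subset S$, there is $s_j>1$ with $d_j\geq s_jd$. On the other hand, the geodesic segments $[o,\gamma o]$ of $\widetilde S$ lie over a fixed compact subset of $S$. On that set the hyperbolic metrics of $D_j$ converge uniformly to that of $S$. So for each $s>1$ we have $d_j\leq sd$ when $j$ is large. Now apply Theorem~\ref{thm-criterion}.
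\end{proof}

For the annulus $\{1<\abs{z}<e^\mu\}$ the generator has translation length $2\pi^2/\mu$. The corollary then gives Zaffran's condition $\mu\log r\leq2\pi^2$, where $r$ is the larger of the spectral radii of the monodromy and its inverse.

\section{The proof of Theorem~\ref{thm-main}(b)}\label{sec-threefold}

\subsection{Universal vector extensions}
Let $f:A\to S$ be an abelian scheme over a smooth connected affine variety, and put $\mathcal H=R^1f_*\oo_A$. Its {\em universal vector extension} $\pi:A^\natural\to S$ is a smooth commutative group scheme, an extension of $A$ by the vector group $\mathcal H^\vee$. We need two standard facts about it \cite[Chapter I]{mazur}.
\begin{enumerate}[(i)]
\item The torsor $A^\natural\to A$ has class $\mathrm{id}\in\operatorname{End}(\mathcal H)=H^1(A,f^*\mathcal H^\vee)$.
\item As a complex manifold over $S$, $A^\natural$ is the quotient of the flat vector bundle with fibres $H_1(A_s,\cx)$ by the local system of lattices $H_1(A_s,\zz)$.
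\end{enumerate}
By (i), $A^\natural$ is affine over $A$, hence quasi-projective. When $A$ has relative dimension one, its fibres are Serre's surfaces. By (ii),
\begin{equation}\label{eq-flat}
A^\natural\cong E(M),\qquad M=H^1(A_s,\zz)\ \text{ with the monodromy action.}
\end{equation}

The following vanishing is known (see \cite{laumon,coleman}, and \cite{zh2} for threefolds). We include the short argument.

\begin{lemma}\label{lem-acyclic}
The variety $A^\natural$ is Hodge-acyclic.
\end{lemma}
\begin{proof}
Filter the direct image of $\oo_{A^\natural}$ on $A$ by the degree along the affine fibres. The graded pieces are $f^*\operatorname{Sym}^k\mathcal H$, $k\geq0$. Since $R^qf_*\oo_A=\Lambda^q\mathcal H$ and $S$ is affine, the first page of the associated spectral sequence consists of the global sections of $\operatorname{Sym}^k\mathcal H\otimes\Lambda^q\mathcal H$. By (i), its differential
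\[ \operatorname{Sym}^k\mathcal H\otimes\Lambda^q\mathcal H\longrightarrow\operatorname{Sym}^{k-1}\mathcal H\otimes\Lambda^{q+1}\mathcal H\]
is, up to sign, the exterior derivative of polynomial differential forms. In characteristic zero this complex is exact except at $k=q=0$. Hence $H^q(A^\natural,\oo)=0$ for $q>0$.

A vector bundle on $S$ is a direct summand of a trivial one, so its pullback to $A^\natural$ has no higher cohomology either. By translation invariance, $\Omega^1_{A^\natural/S}$ is such a pullback. Therefore $\Omega^p_{A^\natural}$ has a finite filtration whose graded pieces are pullbacks, and the lemma follows.
\end{proof}

\begin{corollary}\label{cor-abelian}
The Hodge-acyclic variety $A^\natural$ is Stein if and only if the monodromy group of $A\to S$ is finite.
\end{corollary}
\begin{proof}
The monodromy representation is semisimple \cite[Th\'eor\`eme 4.2.6]{deligne}. So is its restriction to a normal subgroup of finite index. A semisimple unipotent representation is trivial. Now use \eqref{eq-flat} and Theorem~\ref{thm-algebraic}.
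\end{proof}

\subsection{The threefold $Y$}
Let $S=\cx\setminus\{0,1\}$, let $A\to S$ be the Legendre family $y^2=x(x-1)(x-t)$, and put $Y=A^\natural$. By Lemma~\ref{lem-acyclic}, $Y$ is Hodge-acyclic.

Up to sign, the monodromy group is the principal congruence subgroup of level two in $SL_2(\zz)$. It thus contains, up to sign, the matrix $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, with eigenvalues $3\pm2\sqrt2$. Hence $M_u=0$. By \eqref{eq-reduction}, every holomorphic function on $Y$ comes from $S$, and $Y$ is not Stein. Base change to $S\times\cx^{n-3}$ gives the example $Y\times\cx^{n-3}$ in dimension $n$.

It remains to study the analytic cohomology of $Y$. The holomorphic tangent bundle of a flat torus bundle is pulled back from the base, and holomorphic vector bundles on an open Riemann surface are trivial. So each $\Omega^p$ is holomorphically trivial, and it is enough to treat $p=0$.

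If $H^{0,1}(Y)$ were zero, the exact sequence defined by multiplication by $t-2$ would extend every holomorphic function on the fibre over $t=2$ to $Y$. This is impossible, so $H^{0,1}(Y)\neq0$.

Cover $S$ by
\[ U=\cx\setminus\bigl((-\infty,0]\cup[1,\infty)\bigr),\qquad V=\{\Re t<0\}\cup\{\Re t>1\}.\]
The bundle is trivial over both sets, so their preimages form a Stein cover of $Y$. By Leray's theorem, whose isomorphism is topological,
\[ H^{0,1}(Y)\cong\oo(Y|_{U\cap V})\big/\bigl(\oo(Y|_U)+\oo(Y|_V)\bigr).\]
Trivialize $Y|_U=U\times T$. The set $U\cap V$ is a disjoint union of four quadrants. By Laurent expansion and Runge's theorem, finite sums $\sum_mp_m(t)\chi_m$ with polynomial coefficients are dense in $\oo((U\cap V)\times T)$. These sums belong to $\oo(Y|_U)$. So the denominator is dense, and the quotient topology is indiscrete. This proves Theorem~\ref{thm-main}(b). \qed

\section{Surfaces with vanishing Hodge cohomology}\label{sec-surfaces}

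A Hodge-acyclic curve is not complete, hence is affine. For surfaces we use Mohan Kumar's classification \cite{kumar} (see also \cite{zh1}). A Hodge-acyclic surface is of one of the following three kinds.
\begin{enumerate}[(1)]
\item An affine surface.
\item A Serre surface.
\item A surface $X\setminus D$, where $X$ is a smooth projective rational surface and $D$ is an anticanonical divisor. The support of $D$ is a configuration of $(-2)$-curves of type $\widetilde E_8$ or $\widetilde D_8$, and $\oo(D)|_D$ is not torsion.
\end{enumerate}
Only (3) needs attention.

We say that a compact curve $Z$ in a complex surface has a {\em barrier} if, for some neighbourhood $U$ of $Z$, there is a smooth strictly plurisubharmonic function on $U\setminus Z$ which tends to $+\infty$ at $Z$. Ueda \cite[Theorems 1 and 3]{ueda} proved the following: if $Z$ is smooth and has trivial normal bundle, then either $\oo(Z)$ is trivial near $Z$, or $Z$ has a barrier. We need an analogue for cycles of rational curves. (Other results for nodal curves are in \cite{koike}.) Below, $NZ$ denotes the thickening of $Z$ of order $N$.

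\begin{lemma}\label{lem-cycle}
Let $Z$ be a cycle of $k\geq3$ smooth rational $(-2)$-curves in a complex surface. Suppose that $\oo(Z)$ is trivial on $Z$, but not on $NZ$ for some $N$. Then $Z$ has a barrier.
\end{lemma}
\begin{proof}
{\em Step 1: coordinates.} The infinite cyclic cover of a small neighbourhood of $Z$ contains a chain $(Z_i)_{i\in\zz}$. Its deck transformation $\gamma$ satisfies $\gamma Z_i=Z_{i+k}$. A finite subchain is the exceptional set of a singularity of type $A$, so a neighbourhood of it is biholomorphic to the toric model. Thus, near an arbitrarily long subchain centred at $Z_0$, we have toric coordinates $(z,w)$, where $w$ vanishes to order $1$ and $z$ to order $i$ on $Z_i$.

Comparing divisors, we see that $(w\circ\gamma)/w$ and $(z\circ\gamma)/(zw^k)$ are holomorphic and nowhere zero near a subchain $\bigcup_{\abs{i}<K}Z_i$, with $K$ as large as we like. Holomorphic functions near this subchain are convergent power series in $w$, $zw^K$ and $z^{-1}w^K$. Put
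\[ \sigma=\frac{\log\abs{z}}{k\log\abs{w}},\]
and work in the region $\abs{\sigma}\leq5$ with $\abs{w}$ small. If $K$ is large, then
\begin{equation}\label{eq-deck}
w\circ\gamma=g(w)\bigl(1+O(w^{2N})\bigr),\qquad z\circ\gamma=zw^ku(w)\bigl(1+O(w^{2N})\bigr),
\end{equation}
where $g$ and $u$ are holomorphic and $u(0)\neq0$. The error terms are holomorphic multiples of $w^{2N}$. By Cauchy's estimates, their derivatives in $(\log z,\log w)$ are also $O(\abs{w}^{2N})$.

The function $w$ generates the pullback of $\oo(-Z)$. Triviality on $Z$ therefore means $g'(0)=1$. If $g(w)\equiv w\bmod w^{N+1}$, then $w$ would descend to a generator of $\oo(-Z)$ on $NZ$. Hence
\[ g(w)=w+cw^{n+1}+\cdots,\qquad c\neq0,\quad1\leq n<N.\]

{\em Step 2: an approximating flow.} Truncating the formal infinitesimal generator of $g$, we get a polynomial $v(w)=cw^{n+1}+\cdots$ whose flow $g_t$ satisfies $g_1=g\cdot(1+O(w^{2N}))$. The operator $\int_0^1g_t^*\,dt$ is unipotent on $\cx[w]/(w^{2N})$. So there is a polynomial $B_0$ such that $B=k\log w+B_0(w)$ satisfies
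\[ \int_0^1B(g_tw)\,dt=k\log w+\log u(w)+O(w^{2N}).\]
Put $b=\Re B$ and $\Lambda=\abs{\log\abs{w}}$, so that $b=-k\Lambda+O(1)$. Consider the real flow
\[ \dot w=v(w),\qquad(\log\abs{z})^{\boldsymbol\cdot}=b(w).\]
By \eqref{eq-deck}, its time-one map agrees with $\gamma$ in the variables $(\log\abs{z},\log w)$, up to errors which are $O(\abs{w}^{2N})$ together with their derivatives.

Let $s=s(z,w)$ be the time since the orbit crossed $\{\abs{z}=1\}$. It is smooth, and $s=\sigma+O(1/\Lambda)$. Define
\[ W=g_{-s}(w),\qquad\Phi=\abs{W}^{-2n}.\]
Then $\Phi$ is invariant under the flow, and its derivatives of order at most three in $(\log z,\log w)$ are $O(\abs{w}^{-2n})$. Since $n<N$, it follows that on $\{\abs{\sigma}\leq1\}$
\begin{equation}\label{eq-almost}
\Phi\circ\gamma^j-\Phi=O(\abs{w}^2)\qquad(\abs{j}\leq2),
\end{equation}
together with two derivatives in these variables.

{\em Step 3: the Levi form.} Choose local primitives $a$ and $H$ with $da=dw/v(w)$ and $dH=B\,da$. We regard $H$ as a function of $a$, so that $H''=v\,dB/dw=O(\abs{w}^n)$. The flow translates $a$. Hence the value of $a$ at $W$ is $A=a-s$, and the definition of $s$ reads
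\begin{equation}\label{eq-implicit}
\Re H(A)=\Re H(a)-\log\abs{z}.
\end{equation}
Applying $\partial$ gives $2b(W)\,\partial s=d\log z+O(\abs{w}^n)\,da$. Consequently the Hermitian form
\[ \Theta=\abs{\partial A}^2+\abs{\partial\overline A}^2=\abs{da-\partial s}^2+\abs{\partial s}^2\]
satisfies
\begin{equation}\label{eq-theta}
\Theta\geq c_1\Lambda^{-2}\left(\abs{d\log z}^2+\abs{d\log w}^2\right)
\end{equation}
for some $c_1>0$.

Write $\levi$ for the Levi form. For a real function $\psi$ of one complex variable, the chain rule gives
\begin{equation}\label{eq-chain}
\levi(\psi(A))=\bigl(\psi_{A\overline A}+O(\abs{\psi_{AA}})\bigr)\Theta-2\Re(\psi_A)\,\levi(s).
\end{equation}
Take first $\psi=\Re H$. The left side vanishes by \eqref{eq-implicit}, so $\levi(s)=O(\abs{w}^n/\Lambda)\,\Theta$.

Take next $\psi=\abs{F}^2$, where $F=W^{-n}$ is regarded as a function of $A$. Here $F'=-nc+O(\abs{w})$ and $F''=O(\abs{w}^{n+1})$. Hence
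\[ \psi_{A\overline A}=n^2\abs{c}^2+O(\abs{w}),\qquad\psi_{AA}=O(\abs{w}),\qquad\psi_A=O(\abs{w}^{-n}).\]
Substitution in \eqref{eq-chain} yields
\begin{equation}\label{eq-levi}
\levi(\Phi)=\bigl(n^2\abs{c}^2+O(1/\Lambda)\bigr)\Theta.
\end{equation}

{\em Step 4: patching.} Choose a smooth $\chi\geq0$ with compact support in $(-1,1)$ and $\sum_j\chi(t+j)=1$. Extend $\chi_0=\chi(\sigma)$ by zero. Since $\sigma\circ\gamma=\sigma+1+O(1/\Lambda)$, the function
\[ \Phi^\flat=\frac{\sum_j(\chi_0\Phi)\circ\gamma^j}{\sum_j\chi_0\circ\gamma^j}\]
is well defined near the chain and off it, and it is $\gamma$-invariant.

Every orbit close to the chain meets $\{\abs{\sigma}\leq1\}$. In that region only the terms with $\abs{j}\leq2$ contribute, and the cutoffs have bounded derivatives in $(\log z,\log w)$. So \eqref{eq-almost} gives $\Phi^\flat-\Phi=O(\abs{w}^2)$ together with two derivatives. By \eqref{eq-theta} and \eqref{eq-levi}, $\Phi^\flat$ is strictly plurisubharmonic for small $\abs{w}$. It tends to $+\infty$ at the chain, and it descends to a barrier for $Z$.
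\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(a)]
Let $Y=X\setminus D$ be of the third kind. It contains no compact curve. Otherwise the Chern class of an ample line bundle, which vanishes in $H^1(Y,\Omega^1)$, would have positive degree on that curve. So it is enough to find a barrier for $D$. Indeed, $Y$ is then strongly pseudoconvex without compact curves, and hence Stein \cite{grauert}.

By adjunction, $D$ has degree zero on each of its components. Thus $D=rD_0$, where $D_0$ carries the multiplicities of the Kodaira fibre $II^*$ or $I_4^*$. Let $e$ be the largest of these multiplicities, so that $e=6$ or $e=2$ respectively. On a neighbourhood $U$ retracting to $D$, the bundle $\oo(D_0)$ is topologically trivial. By the exponential sequence, $\oo(D_0)=L^e$ with $L$ topologically trivial.

Contract the components of multiplicity less than $e$. The resulting surface $\overline U$ has singularities $A_1,A_2,A_5$ in the first case, and four singularities $A_1$ in the second. These are rational, so $L$ descends to $\overline U$ (see \cite[Chapter III]{bhpv}). The section of $L^e$ defining $D_0$ descends to a section $\theta$ with divisor $eC$. Here $C$ is a smooth rational curve in the first case, and a chain of five rational curves in the second. In particular $L|_C$ is trivial.

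Let $\varpi:U'\to\overline U$ be the normalization of the cyclic cover $\{\ell\in L\colon\ell^e=\theta\}$. At a smooth point of $\overline U$, the section $\theta$ is locally an $e$-th power, and $\varpi$ is unramified. At a singular point $\cx^2/\mu_h$, the curve $C$ is the image of a coordinate axis. Over such a point, $U'$ consists of $e/h$ copies of $\cx^2$.

So $U'$ is smooth, and the tautological section $\ell$ defines the reduced curve $Z=\varpi^{-1}(C)$. Thus $\oo(Z)=\varpi^*L$, and this bundle is trivial on $Z$. In the first case $Z$ is a cyclic cover of $\mathbb P^1$ with branching $(2,3,6)$, hence an elliptic curve. In the second case $Z$ is a cycle of eight rational curves. These have self-intersection $-2$, because $Z$ has degree zero on each.

Put $N=er$. We claim that $\oo(Z)$ is not trivial on $NZ$. Suppose that it has a nowhere vanishing section there. Since $Z$ is compact and connected, the restriction of this section to $Z$ is pulled back from $C$. So its average over the Galois group is still nowhere zero. As $NZ$ is the inverse image of $\{\theta^r=0\}$, the average trivializes $L$ on $\{\theta^r=0\}$. Pulling back to $U$, we find that $\oo(D)|_D=L^{er}|_D$ is trivial, contrary to (3).

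Ueda's theorem in the first case, and Lemma~\ref{lem-cycle} in the second, now give a barrier for $Z$. The covering $U'\setminus Z\to U\setminus D$ is unramified, so the sum of the Galois translates of this barrier descends to a barrier for $D$.
\end{proof}

\bigskip
\noindent{\bf Remarks:}

\smallskip\noindent
(1) Let $\Gamma\subset SL_2(\zz)$ be a finitely generated group whose nontrivial elements are all hyperbolic. Let $S$ be the quotient of the upper half plane by $\Gamma$, and let $M=\zz^2$. Then $\norm{\gamma}$ is comparable to $e^{d(\gamma)/2}$. By Corollary~\ref{cor-bordered}, $E(M)$ is Stein if and only if the critical exponent of $\Gamma$ is at most $1/2$. A cyclic group has exponent $0$. Together with Lemma~\ref{lem-unip} for the parabolic elements, this shows that the pullback of the threefold $Y$ to any covering of its base with cyclic fundamental group is Stein.

\smallskip\noindent
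(2) The hypothesis in Theorem~\ref{thm-main} concerns algebraic cohomology. The analytic groups $H^{p,1}(Y)$ do not vanish, so we make no claim about the form of Serre's question in which analytic cohomology is assumed to vanish.

\smallskip\noindent
(3) The varieties of Corollary~\ref{cor-abelian} carry the functions of their affine base. We do not know whether a Hodge-acyclic variety of positive dimension can have no nonconstant holomorphic function at all.

\end{document}
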